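\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\kp}{\kappa_{+}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Analytic content and the Painlev\'e problem\\ for harmonic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the analytic content of an arbitrary compact set in $\R^N$, up to factors depending only on $N$, and shows that it vanishes precisely when every curl-free field can be uniformly approximated on the set by harmonic vector fields. The main step is a solution of the Painlev\'e problem for harmonic vector fields in all dimensions, which extends theorems of Tolsa and Volberg. The proof uses a sweeping process to make a weak estimate improve itself.
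\end{abstract}

\section{Introduction}

\footnotetext{\noindent 2020 \textit{Mathematics Subject Classification} 31B05, 31B15, 30G35, 41A30, 42B20.\par
\noindent\textit{Keywords:} analytic content, harmonic vector fields, removable singularities, Lipschitz harmonic capacity, uniform approximation}

The \textit{analytic content} of a compact plane set $K$ is the uniform distance on $K$ from $\overline z$ to the functions that are analytic near $K$. This number plays two roles. It satisfies geometric estimates which imply the isoperimetric inequality (see \cite{GaKh}). Also, by the Stone--Weierstrass theorem, it vanishes exactly when rational functions are dense in $C(K)$. Vitushkin \cite{Vi} described the sets with this property in terms of analytic capacity, and Tolsa's solution of the Painlev\'e problem \cite{To1} gave that capacity a geometric meaning.

Gustafsson and Khavinson \cite{GK} carried the notion over to $\R^N$ $(N\ge2)$. A $C^1$ vector field $f$ is called \textit{harmonic} if $\dv f=0$ and $\curl f=0$. Given a compact set $K\subset\R^N$, let $H(K)$ be the space of vector fields that are harmonic on some neighbourhood of $K$. We write $\|f\|_K=\sup_K|f|$ and define
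\begin{align*}
\lambda(K)&=\inf\{\|x-f\|_K:f\in H(K)\},\\
\lambda_1(K)&=\inf\{\|x-\nabla h\|_K:h\text{ is a harmonic function near }K\}.
\end{align*}
Thus $\lambda(K)\le\lambda_1(K)$. For a smoothly bounded domain $\Omega$ one defines $\lambda(\Omega)$ in the same way, using fields that are continuous on $\overline\Omega$ and harmonic on $\Omega$. The first role of analytic content is now understood in all dimensions. The lower bound below is from \cite{GK}, and the upper bound, conjectured there, was proved by Gardiner, Ghergu and Sj\"odin \cite{GGS}.

\begin{thma}\label{A}
If $\Omega\subset\R^N$ is a smoothly bounded domain with volume $V$ and surface area $P$, and $r_\Omega$ is the radius of a ball of volume $V$, then
\[
\frac{NV}{P}\le\lambda(\Omega)\le r_\Omega .
\]
\end{thma}

Neither bound gives the true size of $\lambda$: a long thin tube has large volume and small analytic content, while corrugating a sphere increases $P$ and has little effect on $\lambda$. Further, harmonic vector fields do not form an algebra when $N\ge3$, so the Stone--Weierstrass theorem no longer explains what the equation $\lambda(K)=0$ means. We will settle both matters. They depend on a third question, namely which sets are removable for bounded harmonic vector fields, and we begin with that.

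Let $k(x)=x/(\sigma_N|x|^N)$, where $\sigma_N$ is the area of the unit sphere, and let $R\mu=k*\mu$ be the Newtonian field of a (positive) measure $\mu$. For $E\subset\R^N$ we define
\[
\kp(E)=\sup\{\mu(\R^N):\supp\mu\text{ is a compact subset of }E\text{ and }\|R\mu\|_\infty\le1\},
\]
where $\|\cdot\|_\infty$ is the norm of $L^\infty(\R^N)$. Admitting real distributions in place of measures gives the Lipschitz harmonic capacity of Paramonov \cite{Pa}, which Volberg \cite{Vo} showed to be comparable to $\kp$. A compact set $E$ is called \textit{removable} if, for each open set $W\supset E$, every bounded harmonic vector field on $W\setminus E$ extends to a harmonic vector field on $W$. Throughout, $C$ denotes a positive constant, depending only on $N$ unless otherwise stated, which may change from line to line.

\begin{theorem}\label{main}
Let $E\subset\R^N$ be compact.\newline
(i) If $f$ is a harmonic vector field on $\R^N\setminus E$ and $|f|\le1$, then the flux of $f$ through any sphere surrounding $E$ is at most $C\kp(E)$.\newline
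(ii) The set $E$ is removable if and only if $\kp(E)=0$.
\end{theorem}

When $N=2$ this is Tolsa's theorem \cite{To1}. When $f$ is the gradient of a Lipschitz function on $\R^N$ it is Volberg's theorem \cite{Vo}. The general case is not covered by these results. A harmonic field may circulate around $E$, and even a single-valued potential of $f$ need only be Lipschitz for the inner metric of $\R^N\setminus E$. Thus $E$ may carry both $\dv f$ and $\curl f$, and the fields that they generate need not be bounded separately.

Theorem \ref{main} makes the known geometry of $\kp$ available for harmonic vector fields. For instance, it follows from Nazarov, Tolsa and Volberg \cite{NToV} that a compact set of finite $(N-1)$-dimensional Hausdorff measure is removable if and only if it is purely $(N-1)$-unrectifiable. For arbitrary compact sets, D\k{a}browski and Tolsa \cite{DT} have described $\kp$ by a purely metric potential.

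We can now say that analytic content is comparable to the radius of the largest ball that lies in $K$ apart from a set of small capacity. (Maz'ya and Shubin \cite{MS} described the first Dirichlet eigenvalue in a similar way, using Newtonian capacity.) Let $B(x,r)$ denote the open ball with centre $x$ and radius $r$, and let $\sup\emptyset=0$.

\begin{theorem}\label{size}
There is a constant $\varepsilon_N\in(0,1)$ such that, for every compact set $K\subset\R^N$,
\[
C^{-1}\varrho(K)\le\lambda(K)\le\lambda_1(K)\le C\varrho(K),
\]
where
\[
\varrho(K)=\sup\{r>0:\kp(B(x,r)\setminus K)\le\varepsilon_Nr^{N-1}\text{ for some }x\in\R^N\}.
\]
\end{theorem}

In particular, $\lambda$ and $\lambda_1$ are comparable, whatever the topology of $K$. The next result replaces the Stone--Weierstrass theorem. It says that, up to a constant factor, no curl-free field is harder to approximate than $x$.

\begin{theorem}\label{approx}
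Let $K\subset\R^N$ be compact. If $f$ is a curl-free $C^1$ vector field on a neighbourhood of $K$, then
\begin{equation}\label{jack}
\inf\{\|f-g\|_K:g\in H(K)\}\le C\lambda(K)\|\dv f\|_K .
\end{equation}
Further, the following are equivalent:\newline
(a) $\lambda(K)=0$;\newline
(b) there exists $c>0$ such that $\kp(B(x,r)\setminus K)\ge cr^{N-1}$ for all $x$ and $r$;\newline
(c) every curl-free $C^1$ field near $K$ is a uniform limit on $K$ of fields in $H(K)$;\newline
(d) every function in $C^1(\R^N)$ is a limit, in $C^1_{\mathrm{loc}}(\R^N)$, of functions that are harmonic near $K$.
\end{theorem}

The equivalence of (b) and (d) is known \cite{Pa,Vo}; the point is that (a) implies them. The restriction to curl-free fields in (c) is needed. If $K$ is a disc in the plane $x_3=0$ of $\R^3$, then $\lambda(K)=0$, because the harmonic field $(x_1,x_2,-2x_3)$ equals $x$ on $K$. However, $(-x_2,x_1,0)$ cannot be approximated, by Stokes' theorem. For other ways in which approximation by harmonic fields differs from rational approximation, see \cite{HS,Du}. We arrive at the following conclusions.

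\begin{corollary}\label{cor}
Let $K\subset\R^N$ be compact.\newline
(i) The gradients of functions harmonic near $K$ are dense in $C(K;\R^N)$ if and only if $\lambda(K)=0$ and $K$ supports no non-zero divergence-free vector measure. If $K$ contains no rectifiable arc, then $H(K)$ is dense in $C(K;\R^N)$ if and only if $\lambda(K)=0$.\newline
(ii) If $\Psi$ is a bilipschitz homeomorphism of $\R^N$, then $\lambda(\Psi(K))$ is comparable to $\lambda(K)$, with constants depending only on $N$ and the bilipschitz constant.
\end{corollary}

The proofs in \cite{To1,Vo} use a $T(b)$ theorem with a scalar function $b$, whereas here the sources of the field are vector-valued. We argue differently. From the $T(1)$ theorem we first obtain a weak inequality, which says only that a source carried by a set of small capacity must exhibit some cancellation. We then spread each point of the source over a ball of variable radius. Like the partial balayage used in \cite{GGS}, this sweeping keeps the field bounded. It allows the weak inequality to be applied twice, at large and at small scales, so that the cancellation factors multiply. Iteration gives the theorem. Since we do not use the main theorems of \cite{To1,Vo} here, we also obtain short new proofs of them. The decomposition in Lemma \ref{whitney} is a variant of one from \cite{To1}, and the stopping radius in \S\ref{first} is modelled on the suppressed kernels of Nazarov, Treil and Volberg (see \cite{Tob}).

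Later we will see that the same capacity describes the removable sets for the equations of linear elasticity.

\section{Proof of Theorem \ref{main}}

\subsection{Tools for the proof}

Let $n=N-1$, let $m$ be Lebesgue measure, and let $\|\cdot\|_1$ be the norm of $L^1(\R^N)$. We identify an integrable function $\sigma$ with the measure $\sigma m$, and so write $|\sigma|(A)$ for $\int_A|\sigma|\,dm$.

Let $\Lambda$ be the exterior algebra of $\R^N$, with its usual inner product. For $v\in\R^N$ and $s\in\Lambda$ we write $v\cdot s=v\wedge s+\iota_vs$, where $\iota_v$ is contraction with $v$. The map $s\mapsto v\cdot s$ is symmetric and its square is $|v|^2I$, so
\begin{equation}\label{iso}
|v\cdot s|=|v|\,|s| .
\end{equation}
The Dirac operator $DF=\sum_je_j\cdot\partial_jF$ acts on $\Lambda$-valued functions and satisfies $D^2=\Delta$. If $f$ is a vector field, then $Df=\dv f+\curl f$, where the two terms have degrees $0$ and $2$. Thus $f$ is harmonic if and only if $Df=0$. The \textit{Cauchy transform} of a compactly supported $\Lambda$-valued distribution $T$ is the convolution
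\[
\cC T=\sum_je_j\cdot(k_j*T).
\]
Since $k$ is the gradient of the fundamental solution of $\Delta$, we have $D\cC T=T=\cC DT$. Also, $\cC\mu=R\mu$ when $\mu$ is scalar. Theorem \ref{main} will follow from the next result.

\begin{theorem}\label{dirac}
If $T$ is a $\Lambda$-valued distribution supported by a compact set $E$, and $\cC T$ is bounded, then
\[
|\langle T,1\rangle|\le C\kp(E)\|\cC T\|_\infty .
\]
\end{theorem}

We will use Vitushkin's localization in the following form.

\begin{lemma}\label{loc}
Let $F:\R^N\to\Lambda$ be bounded and measurable, and let $T=DF$. Let $\varphi$ be a real Lipschitz function supported by $\overline{B(x,r)}$, with $|\nabla\varphi|\le a/r$. If either $\varphi$ is smooth or $T$ is a continuous function, then
\[
\|\cC(\varphi T)\|_\infty\le Ca\|F\|_\infty\quad\text{and}\quad|\langle T,\varphi\rangle|\le Car^n\|F\|_\infty .
\]
\end{lemma}

\noindent\textbf{Proof. }We have $D(\varphi F)=\varphi T+\nabla\varphi\cdot F$, as is seen in the second case by mollifying $\varphi$. Hence
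\[
\cC(\varphi T)=\varphi F-\cC(\nabla\varphi\cdot F)\quad\text{and}\quad\langle T,\varphi\rangle=-\int\nabla\varphi\cdot F\,dm .
\]
It remains to note that $|\varphi|\le a$, and that the integral of $|k|$ over any ball of radius $r$ is at most $Cr$. \qed

\bigskip

We fix a radial function $\phi\ge0$ in $C_c^\infty(B(0,1))$ with integral $1$, and define $\phi_r(x)=r^{-N}\phi(x/r)$ and $k_r=k*\phi_r$. We also let $\phi_0$ be the unit mass at $0$, and $k_0=k$. By Newton's theorem,
\begin{equation}\label{newton}
k_r(x)=(1-\psi(x/r))k(x),\quad\text{where}\quad\psi(x)=\int_{\{|y|>|x|\}}\phi\,dm .
\end{equation}
The function $\psi$ is Lipschitz and vanishes outside $B(0,1)$. Thus $k_r(x)=k(x)$ when $|x|\ge r$. Further,
\begin{equation}\label{kr}
|k_r(x)|\le C(r+|x|)^{-n},\qquad|\nabla k_r(x)|\le C(r+|x|)^{-N}.
\end{equation}

Let $\sigma$ be a bounded, compactly supported function with values in $\R$, $\R^N$ or $\Lambda$. We write $k_r*\sigma$ for the array of convolutions of components of $k_r$ with components of $\sigma$, and define
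\[
\Theta_\sigma(x,r)=|k_r*\sigma(x)|+r^{-n}|\sigma|(B(x,r)),\qquad\cM\sigma(x)=\sup_{r>0}\Theta_\sigma(x,r).
\]
The function $\cM\sigma$ is lower semicontinuous and tends to $0$ at infinity. If $|x-z|\le12r$, then $|k_r(x-y)-k_r(z-y)|\le Cr(r+|z-y|)^{-N}$ by (\ref{kr}). Integrating over dyadic annuli centred at $z$, and noting that $B(x,r)\subset B(z,13r)$, we obtain
\begin{equation}\label{move}
\Theta_\sigma(x,r)\le C\cM\sigma(z)\qquad(|x-z|\le12r).
\end{equation}

Our only input from harmonic analysis in this section is the following composite result of Nazarov, Treil and Volberg. Part (a) is a case of the $T(1)$ theorem \cite{NTV2}, and part (b) is from \cite{NTV1}. (See also Chapters 2 and 9 of \cite{Tob}.) We write
\[
R_r\sigma(x)=\int_{\{|x-y|>r\}}k(x-y)\,d\sigma(y),\qquad R_*\sigma=\sup_{r>0}|R_r\sigma| .
\]

\begin{thma}\label{NTV}
Let $\mu$ be a compactly supported measure such that $\mu(B(x,r))\le r^n$ for all $x$ and $r$.\newline
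(a) If $R_*\mu\le1$ on $\R^N$, then the operators $g\mapsto R_r(g\mu)$ $(r>0)$ have norm at most $C$ on $L^2(\mu)$.\newline
(b) If these operators are uniformly bounded on $L^2(\mu)$, then
\[
\mu(\{R_*\sigma>t\})\le A|\sigma|(\R^N)/t\qquad(t>0)
\]
for every finite signed measure $\sigma$, where $A$ depends only on the kernel and the $L^2$ bound. This remains true if $k$ is replaced by any odd kernel that is smooth away from $0$ and homogeneous of degree $-n$.
\end{thma}

\begin{lemma}\label{weak}
Let $\mu$ be a compactly supported measure for which $R\mu$ is bounded, and let $\sigma$ be as in the definition of $\cM$. Then, for $t>0$,
\[
\mu(\{\cM\sigma>t\})\le C\|R\mu\|_\infty\frac{\|\sigma\|_1}{t},\quad\text{and hence}\quad\kp(\{\cM\sigma>t\})\le C\frac{\|\sigma\|_1}{t}.
\]
\end{lemma}

\noindent\textbf{Proof. }We may assume that $\|R\mu\|_\infty=1$. Then $\mu(B(x,r))\le Cr^n$, by Lemma \ref{loc}. Since $k_r*\mu=\phi_r*R\mu$ is bounded by $1$, it follows from (\ref{newton}) and (\ref{kr}) that $R_*\mu\le C$. Thus Theorem \ref{NTV} applies to $\mu/C$ and each component $\sigma_l$ of $\sigma$. We also have
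\[
\cM\sigma(x)\le C\sum_lR_*\sigma_l(x)+C\sup_{r>0}r^{-n}|\sigma|(B(x,r)).
\]
The last term satisfies the required weak type estimate by the Vitali covering lemma and the growth bound on $\mu$. \qed

\bigskip

The next lemma is a standard type of duality argument (cf. \cite{DO}). If $\sigma$ is a bounded, compactly supported vector field, we define
\[
P\sigma(x)=\int\langle k(y-x),\sigma(y)\rangle\,dm(y).
\]
This function is continuous, $|P\sigma|\le N\cM\sigma$, and $\int P\sigma\,d\mu=\int\langle R\mu,\sigma\rangle\,dm$ for any compactly supported measure $\mu$.

\begin{lemma}\label{dual}
Let $E$ be compact and non-empty.\newline
(i) If $a>\kp(E)$, then there exists $\sigma\in C_c^\infty(\R^N;\R^N)$ such that $\|\sigma\|_1\le a$ and $P\sigma>1$ on $E$.\newline
(ii) Any compactly supported measure $\mu$ satisfies $\mu(E)\le C\|R\mu\|_\infty\kp(E)$, provided $R\mu$ is bounded.
\end{lemma}

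\noindent\textbf{Proof. }If (i) fails, then the convex set $\{P\sigma|_E:\sigma\in C_c^\infty,\ \|\sigma\|_1\le a\}$ is disjoint from the open convex set $\{g\in C(E):g>1\}$. By the Hahn--Banach theorem there is a non-zero signed measure $\mu$ on $E$ such that $\int P\sigma\,d\mu\le\int g\,d\mu$ for all such $\sigma$ and $g$. Since $g$ may be increased arbitrarily, $\mu$ is positive. Taking the supremum over $\sigma$ and the infimum over $g$, we obtain $a\|R\mu\|_\infty\le\mu(E)$. This contradicts the choice of $a$.

With $\sigma$ as in (i) we have $E\subset\{\cM\sigma>1/N\}$, so (ii) follows from Lemma \ref{weak} on letting $a\to\kp(E)$. \qed

\bigskip

We now describe the sweeping process. By a \textit{radius function} we mean a bounded function $\Phi:\R^N\to[0,\infty)$ with Lipschitz constant at most $1/2$. For such a function,
\begin{equation}\label{rad1}
\max\{|x-y|,\Phi(y)\}\ge\tfrac23\Phi(x)\qquad(x,y\in\R^N)
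\end{equation}
and
\begin{equation}\label{rad2}
\tfrac23\Phi(x)\le\Phi(y)\le2\Phi(x)\quad\text{whenever}\quad|x-y|\le\Phi(y).
\end{equation}
Given a bounded, compactly supported function $\nu$, we define
\[
\nu^\Phi=\int\phi_{\Phi(y)}(\,\cdot-y)\,\nu(y)\,dm(y).
\]
Thus the mass at $y$ is spread over $B(y,\Phi(y))$, and is left in place if $\Phi(y)=0$. The result has compact support and the same integral as $\nu$.

\begin{lemma}\label{sweep}
Let $\nu\in C_c(\R^N;\Lambda)$, and let $\Phi$ be a radius function that is positive on $\supp\nu$. Then $\nu^\Phi$ is continuous, $\supp\nu^\Phi\subset\{\Phi>0\}$, and
\[
\|\cC\nu^\Phi\|_\infty\le C\|\cC\nu\|_\infty .
\]
\end{lemma}

\noindent\textbf{Proof. }The first two assertions hold because $\Phi$ has a positive lower bound on $\supp\nu$, and by (\ref{rad2}). From (\ref{newton}) we see that
\[
\cC\nu^\Phi(x)=\int k_{\Phi(y)}(x-y)\cdot\nu(y)\,dm(y)=\cC\nu(x)-\cC(\psi_x\nu)(x),
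\]
where $\psi_x(y)=\psi((x-y)/\Phi(y))$ if $\Phi(y)>0$, and $\psi_x(y)=0$ otherwise. If $\Phi(x)=0$, then $\psi_x=0$ by (\ref{rad2}). If $\Phi(x)>0$, then (\ref{rad2}) shows that $\psi_x$ is a Lipschitz function supported by $\overline{B(x,2\Phi(x))}$, and that $|\nabla\psi_x|\le C/\Phi(x)$. Lemma \ref{loc} now bounds the continuous function $\cC(\psi_x\nu)$ by $C\|\cC\nu\|_\infty$. \qed

\bigskip

Our last tool provides a radius function for which the swept set, and also the totality of the local pieces of $E$, have capacity controlled by that of $E$.

\begin{lemma}\label{whitney}
Let $E$ be compact and non-empty, and let $a>\kp(E)$. Then there are a radius function $\Phi$, positive on $E$, and a function $w\ge0$ on $U=\{\Phi>0\}$, such that
\[
\kp(U)\le Ca,\qquad\int_Uw\,dm\le Ca,
\]
and
\begin{equation}\label{pieces}
\kp\bigl(E\cap\overline{B(z,2\Phi(z))}\bigr)\le\Phi(z)^Nw(z)\qquad(z\in U).
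\end{equation}
\end{lemma}

\noindent\textbf{Proof. }We choose $\sigma$ as in Lemma \ref{dual}(i), and define
\[
U=\{\cM\sigma>c_0\},\qquad\Phi(z)=\tfrac1{10}\dist(z,\R^N\setminus U),
\]
where the constant $c_0\in(0,1/N)$ will depend only on $N$. Then $U$ is a bounded open set containing $E$, and $\kp(U)\le Ca/c_0$ by Lemma \ref{weak}.

Let $z\in U$ and $r=\Phi(z)$, and choose $z'\notin U$ with $|z-z'|=10r$. We write $\sigma=\sigma'+\sigma''$, where $\sigma'$ is the restriction of $\sigma$ to $B(z,3r)$. Then
\[
r^{-n}\|\sigma'\|_1\le r^{-n}|\sigma|(B(z',13r))\le Cc_0 .
\]
Now let $x\in\overline{B(z,2r)}$. Since $k(x-y)=k_r(x-y)$ wherever $\sigma''(y)\ne0$, we see from (\ref{kr}) and (\ref{move}) that
\[
|P\sigma''(x)|\le N|k_r*\sigma''(x)|\le C\bigl(\Theta_\sigma(x,r)+r^{-n}\|\sigma'\|_1\bigr)\le Cc_0 .
\]
We fix $c_0$ so that the right hand side is at most $1/2$. Then $P\sigma'\ge1/2$ on the set $E\cap\overline{B(z,2r)}$. Any measure $\mu$ on this set with $\|R\mu\|_\infty\le1$ thus satisfies
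\[
\mu(\R^N)\le2\int P\sigma'\,d\mu=2\int\langle R\mu,\sigma'\rangle\,dm\le2|\sigma|(B(z,3r)).
\]
Hence (\ref{pieces}) holds with $w(z)=2\Phi(z)^{-N}|\sigma|(B(z,3\Phi(z)))$.

Finally, if $|y-z|<3\Phi(z)$, then $\frac7{10}\Phi(z)\le\Phi(y)\le\frac{13}{10}\Phi(z)$. It follows from Fubini's theorem that $\int_Uw\,dm\le C\|\sigma\|_1\le Ca$. \qed

\subsection{A weak form of the inequality}\label{first}

Let $\delta,M>0$. We say that the pair $(\delta,M)$ is \textit{admissible} if
\begin{equation}\label{adm}
\Bigl|\int\nu\,dm\Bigr|\le\delta\|\nu\|_1+M\kp(\supp\nu)\|\cC\nu\|_\infty\qquad(\nu\in C_c(\R^N;\Lambda)).
\end{equation}
This is trivial when $\delta=1$, and we aim to reach $\delta=0$.

\begin{proposition}\label{start}
There is an admissible pair $(\delta_0,M_0)$, depending only on $N$, with $\delta_0<1$.
\end{proposition}

\noindent\textbf{Proof. }We may assume that $\|\cC\nu\|_\infty=1$. Let $E=\supp\nu$, let $s\in\Lambda$ be a unit vector such that $\int\nu\,dm=|\int\nu\,dm|\,s$, and define
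\[
\mu=|\nu|,\qquad\sigma=\nu-\mu s .
\]
We will show that there is a constant $C_0\ge1$, depending only on $N$, such that
\begin{equation}\label{goal}
\|\nu\|_1\le C_0\|\sigma\|_1+C_0\kp(E).
\end{equation}

We first compare $\cM\mu$ with $\cM\sigma$. We have
\[
(k_r*\mu)(x)\cdot s=(\phi_r*\cC\nu)(x)-\int k_r(x-y)\cdot\sigma(y)\,dm(y),
\]
so $|k_r*\mu|\le1+C|k_r*\sigma|$ by (\ref{iso}). Next, let $\varphi$ be a smooth cut-off function for $B(x,r)$ supported by $B(x,2r)$. By Lemma \ref{loc},
\[
\mu(B(x,r))\le\Bigl|\int\varphi\,(\nu-\sigma)\,dm\Bigr|\le Cr^n+|\sigma|(B(x,2r)).
\]
Hence $\cM\mu\le C(1+\cM\sigma)$. In view of (\ref{move}), there is a constant $C_1$ such that
\begin{equation}\label{comp}
\Theta_\mu(x,r)\le C_1(1+\cM\sigma(z))\qquad(z\in B(x,r)).
\end{equation}

Let $\mathcal B$ be the collection of pairs $(x,r)$ for which $\Theta_\mu(x,r)>2C_1$, and let
\[
\Phi(y)=\tfrac12\sup\{(r-|x-y|)^+:(x,r)\in\mathcal B\}.
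\]
Since $\Theta_\mu(x,r)\le C\|\mu\|_1r^{-n}$, the radii that occur in $\mathcal B$ are bounded, so $\Phi$ is a radius function. By construction,
\begin{equation}\label{good}
\Theta_\mu(x,r)\le2C_1\quad\text{whenever}\quad r>2\Phi(x).
\end{equation}
Also, if $\Phi(y)>0$, then $B(y,\Phi(y))\subset B(x,r)$ for some $(x,r)\in\mathcal B$. Thus (\ref{comp}) yields
\begin{equation}\label{bad}
B(y,\Phi(y))\subset\{\cM\sigma>1\}\quad\text{whenever}\quad\Phi(y)>0 .
\end{equation}

We claim that the positive measure $\mu^\Phi$ satisfies $\|R\mu^\Phi\|_\infty\le C$. By Fubini's theorem,
\[
R\mu^\Phi(x)=\int k_{\Phi(y)}(x-y)\,d\mu(y)\quad\text{for almost every }x.
\]
If $\Phi(x)=0$, then $|x-y|\ge\Phi(y)$ for all $y$. The integral then equals $\lim_{r\to0}k_r*\mu(x)$, which has norm at most $2C_1$ by (\ref{good}). If $\Phi(x)>0$, we put $r=3\Phi(x)$. The difference $k_{\Phi(y)}(x-y)-k_r(x-y)$ vanishes when $|x-y|\ge r$, by (\ref{rad2}), and has norm at most $Cr^{-n}$, by (\ref{kr}) and (\ref{rad1}). Hence the integral has norm at most $C\Theta_\mu(x,r)$, and the claim again follows from (\ref{good}).

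We can therefore apply Lemmas \ref{weak} and \ref{dual}(ii) to $\mu^\Phi$. The part of $\mu$ on $\{\Phi>0\}$ is swept into $\{\cM\sigma>1\}$, by (\ref{bad}), and the rest remains on $E$. Thus
\[
\|\nu\|_1=\mu(\{\Phi>0\})+\mu(\{\Phi=0\})\le\mu^\Phi(\{\cM\sigma>1\})+\mu^\Phi(E)\le C\|\sigma\|_1+C\kp(E),
\]
which proves (\ref{goal}).

Since $|\sigma|^2=2|\nu|\,(|\nu|-\langle\nu,s\rangle)$, the Cauchy--Schwarz inequality gives
\[
\|\sigma\|_1^2\le2\|\nu\|_1\Bigl(\|\nu\|_1-\Bigl|\int\nu\,dm\Bigr|\Bigr).
\]
Let $\delta_0=1-(8C_0^2)^{-1}$. If $|\int\nu\,dm|>\delta_0\|\nu\|_1$, then $C_0\|\sigma\|_1\le\|\nu\|_1/2$, and (\ref{goal}) shows that $|\int\nu\,dm|\le\|\nu\|_1\le2C_0\kp(E)$. Hence $(\delta_0,2C_0)$ is admissible. \qed

\subsection{Self-improvement}

The following result is the heart of the proof. It is essential that no constant is lost in the product $\delta_1\delta_2$.

\begin{proposition}\label{product}
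There is a constant $C_*\ge1$, depending only on $N$, such that, if $(\delta_1,M_1)$ and $(\delta_2,M_2)$ are admissible, then so is
\[
\bigl(\delta_1\delta_2,\ C_*(M_1+\delta_1M_2)\bigr).
\]
\end{proposition}

\noindent\textbf{Proof. }Let $\nu\in C_c(\R^N;\Lambda)$, where $\|\cC\nu\|_\infty=1$, let $E=\supp\nu$ and $a>\kp(E)$, and choose $\Phi$, $U$ and $w$ as in Lemma \ref{whitney}. By Lemma \ref{sweep}, the function $\nu^\Phi$ belongs to $C_c(U;\Lambda)$ and $\|\cC\nu^\Phi\|_\infty\le C$. Applying the first admissible pair to $\nu^\Phi$, we obtain
\begin{equation}\label{large}
\Bigl|\int\nu\,dm\Bigr|=\Bigl|\int\nu^\Phi\,dm\Bigr|\le\delta_1\|\nu^\Phi\|_1+CM_1a .
\end{equation}

Now let $z\in U$. Then $\nu^\Phi(z)=\int\varphi_z\nu\,dm$, where $\varphi_z(y)=\phi_{\Phi(y)}(z-y)$ for $y\in U$ and $\varphi_z=0$ elsewhere. By (\ref{rad2}), $\varphi_z$ is a non-negative Lipschitz function supported by $\overline{B(z,2\Phi(z))}$, and $|\nabla\varphi_z|\le C\Phi(z)^{-N-1}$. Hence $\|\cC(\varphi_z\nu)\|_\infty\le C\Phi(z)^{-N}$, by Lemma \ref{loc}. We apply the second admissible pair to $\varphi_z\nu$, and use (\ref{pieces}), to see that
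\[
|\nu^\Phi(z)|\le\delta_2\int\varphi_z(y)|\nu(y)|\,dm(y)+CM_2w(z).
\]
Since $\int_U\varphi_z(y)\,dm(z)=1$ for each $y\in E$, integration with respect to $z$ yields
\[
\|\nu^\Phi\|_1\le\delta_2\|\nu\|_1+CM_2a .
\]
We substitute this into (\ref{large}) and let $a\to\kp(E)$. \qed

\bigskip

\noindent\textbf{Proof of Theorem \ref{dirac}. }Starting from Proposition \ref{start}, and applying Proposition \ref{product} a number of times that depends only on $N$, we obtain an admissible pair $(\delta,M)$ with $C_*\delta\le1/2$. We claim that $(\delta^j,2C_*M)$ is admissible for every $j\ge1$. This is clear when $j=1$. If it holds for some $j$, then it holds for $j+1$, by Proposition \ref{product} and the inequality
\[
C_*(M+2\delta C_*M)\le2C_*M .
\]
Letting $j\to\infty$ in (\ref{adm}), we conclude that
\begin{equation}\label{smooth}
\Bigl|\int\nu\,dm\Bigr|\le2C_*M\,\kp(\supp\nu)\|\cC\nu\|_\infty\qquad(\nu\in C_c(\R^N;\Lambda)).
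\end{equation}

For general $T$ we apply (\ref{smooth}) to $T*\phi_r$. This gives
\[
|\langle T,1\rangle|\le C\kp(E_r)\|\cC T\|_\infty,\quad\text{where}\quad E_r=\{x:\dist(x,E)\le r\}.
\]
It remains to check that $\kp(E_r)\to\kp(E)$ as $r\to0$. Measures $\mu_r$ on $E_r$ with $\|R\mu_r\|_\infty\le1$ have bounded mass for $r\le1$, by Lemma \ref{loc}. Any weak* limit $\mu$ of them, as $r\to0$, is supported by $E$, has the limiting mass, and satisfies $\|R\mu\|_\infty\le1$. The assertion follows. \qed

\subsection{Flux and removability}\label{rem}

We can now prove Theorem \ref{main}. For part (i) we define $f=0$ on $E$ and put $T=Df$, so that $\supp T\subset E$. The function $f-\cC T$ is annihilated by $D$, and so has harmonic components on $\R^N$. Since $\cC T\to0$ at infinity, it is a constant of norm at most $1$. Hence $\|\cC T\|_\infty\le2$. The flux of $f$ equals $\langle\dv f,1\rangle$, which is the scalar part of $\langle T,1\rangle$, so (i) follows from Theorem \ref{dirac}.

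For part (ii), suppose that $\kp(E)=0$. Then $m(E)=0$, because $R(m|_E)$ is bounded. Let $W\supset E$ be open, and let $F$ be any bounded $\Lambda$-valued function on $W$ such that $DF=0$ on $W\setminus E$. If $\varphi\in C_c^\infty(W)$, then $\varphi DF$ is supported by $E$, and has a bounded Cauchy transform by Lemma \ref{loc}. Theorem \ref{dirac} shows that $\langle DF,\varphi\rangle=0$. Thus $DF=0$ on $W$, and $F$ agrees almost everywhere with a smooth solution. In particular, $E$ is removable. (The argument applies equally to differential forms of any degree that are closed and co-closed.)

Conversely, if $\kp(E)>0$, then there is a non-zero measure $\mu$ on $E$ for which $R\mu$ is bounded. This field is harmonic off $E$. It has no harmonic extension to $\R^N$, because its flux through large spheres is $\mu(E)$. \qed

\section{Proof of Theorem \ref{size}}

\subsection{The lower bound}

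We will prove the lower bound for a larger class of approximants.

\begin{lemma}\label{lower}
There are constants $\varepsilon_N\in(0,1)$ and $C_2$, depending only on $N$, with the following property. If $F$ is a $\Lambda$-valued solution of $DF=0$ near a compact set $K$, and $\|x-F\|_K<l$, then
\[
\kp(B(y,r)\setminus K)>\varepsilon_Nr^n\qquad(y\in\R^N,\ r\ge C_2l).
\]
\end{lemma}

\noindent\textbf{Proof. }Multiplying $x-F$ by a suitable cut-off function, we obtain $G\in C_c^\infty(\R^N;\Lambda)$ such that $\|G\|_\infty\le l$ and $DG=N$ near $K$. Let $\varphi\in C_c^\infty(B(y,r))$ satisfy $0\le\varphi\le1$, $\varphi=1$ on $B(y,r/2)$ and $|\nabla\varphi|\le C/r$. The function
\[
\nu=\varphi\,(N-DG)
\]
is supported by a compact subset of $B(y,r)\setminus K$. By Lemma \ref{loc},
\[
\|\cC\nu\|_\infty\le Cr+Cl\quad\text{and}\quad\Bigl|\int\nu\,dm\Bigr|\ge Nm(B(y,r/2))-Clr^n .
\]
If $r\ge C_2l$, where $C_2$ is sufficiently large, then $\|\cC\nu\|_\infty\le Cr$ and $|\int\nu\,dm|\ge r^N/C$. The result now follows from Theorem \ref{dirac}. \qed

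\bigskip

With this choice of $\varepsilon_N$ we have $\varrho(K)\le C_2\lambda(K)$.

\subsection{The upper bound}

Here we use the familiar method of matching moments (cf. \cite{Vi,Pa}).

\begin{lemma}\label{upper}
Let $K$ be compact, let $0<\varepsilon\le1$ and $r>0$, and suppose that $\kp(B(y,r)\setminus K)>\varepsilon r^n$ for all $y\in\R^N$. Then, for any bounded, compactly supported real function $g$, there exists $u\in C^1(\R^N)$ such that $\Delta u=g$ near $K$ and
\[
\|\nabla u\|_\infty\le C\varepsilon^{-1}r\|g\|_\infty .
\]
\end{lemma}

\noindent\textbf{Proof. }We may assume that $\|g\|_\infty=1$. We partition $\R^N$ into a grid of cubes of side $r$. Let $Q$ be one of the finitely many cubes that meet $\supp g$, let $y_0$ be its centre, and let $y_j=y_0+4Nre_j$ $(j=1,\dots,N)$. By hypothesis and mollification there are smooth probability densities $\mu_j$ $(j=0,\dots,N)$, compactly supported in $B(y_j,r)\setminus K$, such that $\|R\mu_j\|_\infty\le\varepsilon^{-1}r^{-n}$.

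Let $b_j$ be the barycentre of $\mu_j$. The matrix with columns $(b_j-b_0)/(4Nr)$ $(j=1,\dots,N)$ differs from the identity by at most $1/2$ in operator norm. We can therefore choose real numbers $c_j$, with $|c_j|\le Cr^N$, so that the function
\[
\tau_Q=g1_Q-\sum_{j=0}^Nc_j\mu_j
\]
annihilates all affine functions. Clearly $\|R\tau_Q\|_\infty\le C\varepsilon^{-1}r$ and $\|\tau_Q\|_1\le Cr^N$. A Taylor expansion of $k$ shows that
\[
|R\tau_Q(x)|\le Cr^{N+2}|x-y_0|^{-N-1}\qquad(|x-y_0|\ge10Nr).
\]
Hence
\[
|R\tau_Q(x)|\le C\varepsilon^{-1}r\,(1+|x-y_0|/r)^{-N-1}\qquad(x\in\R^N).
\]
The sum of these bounds over all cubes of the grid is at most $C\varepsilon^{-1}r$. Thus we may take $u$ to be the convolution of $\sum_Q\tau_Q$ with the fundamental solution of $\Delta$. \qed

\bigskip

If $r>\varrho(K)$, then Lemma \ref{upper} applies with $\varepsilon=\varepsilon_N$. We take $g$ equal to $N$ near $K$, with $\|g\|_\infty=N$. The function $h(x)=|x|^2/2-u(x)$ is then harmonic near $K$, and $|x-\nabla h|\le Cr$. Hence $\lambda_1(K)\le C\varrho(K)$, and Theorem \ref{size} is proved. \qed

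\bigskip

\noindent\textbf{Remark. }For a smoothly bounded domain $\Omega$, the quantity $\lambda(\Omega)$ in Theorem \ref{A} is also comparable to $\varrho(\overline\Omega)$. Clearly $\lambda(\Omega)\le\lambda(\overline\Omega)$. In the other direction, let $f$ be continuous on $\overline\Omega$ and harmonic on $\Omega$. We extend $f$ to a member of $C_c(\R^N;\R^N)$ and write $f=\sum_j\cC(\varphi_jDf)$, where $\{\varphi_j\}$ is a finite smooth partition of unity near $\supp f$. Each term is uniformly continuous, by the formula in the proof of Lemma \ref{loc}, and is annihilated by $D$ off $\supp\varphi_j\setminus\Omega$. If the partition is fine enough, then each of these sets can be moved off $\overline\Omega$ by arbitrarily small translations. Thus $f$ is a uniform limit of solutions of $DF=0$ near $\overline\Omega$, and Lemma \ref{lower} gives $\varrho(\overline\Omega)\le C_2\lambda(\Omega)$.

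\section{Approximation and further consequences}

\noindent\textbf{Proof of Theorem \ref{approx}. }Let $f$ be a curl-free $C^1$ field near $K$, and let $r>\varrho(K)$. We apply Lemma \ref{upper}, with $g$ equal to $\dv f$ on a small compact neighbourhood of $K$ and to $0$ elsewhere. The field $f-\nabla u$ has vanishing divergence and curl near $K$ in the sense of distributions, so it belongs to $H(K)$. Its distance from $f$ is at most $Cr\|g\|_\infty$. We obtain (\ref{jack}) by shrinking the neighbourhood, letting $r\to\varrho(K)$, and using Theorem \ref{size}.

It follows that (a) implies (c). Also, (a) implies (b), by Theorem \ref{size}. Next suppose that (b) holds. To prove (d) it is enough to approximate a function $v\in C_c^\infty(\R^N)$. Lemma \ref{upper} applies with a fixed $\varepsilon$ and arbitrarily small $r$, so there are functions $u_j\in C^1(\R^N)$ such that $\Delta u_j=\Delta v$ near $K$ and $\|\nabla u_j\|_\infty\to0$. The functions $v-u_j+u_j(0)$ are harmonic near $K$ and converge to $v$ in $C^1_{\mathrm{loc}}(\R^N)$. Finally, (c) and (d) each imply (a), as we see by considering $x$ and $|x|^2/2$, respectively. \qed

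\bigskip

For the full Dirac system the planar statement carries over without change: $\lambda(K)=0$ if and only if the solutions of $DF=0$ near $K$ are dense in $C(K;\Lambda)$. Indeed, suppose that $\lambda(K)=0$ and $G\in C_c^\infty(\R^N;\Lambda)$. Applying Lemma \ref{upper} to each component of $DG$, we can solve $\Delta u=DG$ near $K$ with $\|Du\|_\infty$ arbitrarily small, and then $D(G-Du)=0$ near $K$. The converse follows from Lemma \ref{lower} and Theorem \ref{size}.

\bigskip

\noindent\textbf{Proof of Corollary \ref{cor}. }(i) By the Hahn--Banach theorem, the gradients of smooth functions are dense in $C(K;\R^N)$ if and only if $K$ supports no non-zero divergence-free vector measure. The first assertion thus follows from the equivalence of (a) and (d) in Theorem \ref{approx}. Smirnov \cite{Sm} has shown that any divergence-free vector measure is a superposition of measures carried by rectifiable curves in its support. Hence there is no such non-zero measure on $K$ if $K$ contains no rectifiable arc, and the second assertion follows.

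(ii) Let $L$ be the bilipschitz constant of $\Psi$. D\k{a}browski and Tolsa \cite{DT} have shown that the Lipschitz harmonic capacities of a compact set and its image under $\Psi$ are comparable, with constants depending only on $N$ and $L$. By Theorem \ref{dirac} the same is true for $\kp$. Thus, if $r>\varrho(K)$, then
\[
\kp\bigl(B(\Psi(y),Lr)\setminus\Psi(K)\bigr)\ge c\,\kp(B(y,r)\setminus K)>c\,\varepsilon_Nr^n\qquad(y\in\R^N),
\]
where $c=c(N,L)>0$. By Lemma \ref{upper} and Theorem \ref{size}, $\lambda(\Psi(K))\le C(N,L)\lambda(K)$. The reverse inequality follows by considering $\Psi^{-1}$. \qed

\bigskip

We finish with an application to the Lam\'e operator $\mathcal Lu=a\Delta u+b\nabla\dv u$, where $a\ne0$ and $a+b\ne0$. We say that a compact set $E$ is \textit{removable for Lipschitz solutions} if, for each open set $W\supset E$, any Lipschitz field $u$ on $W$ that satisfies $\mathcal Lu=0$ on $W\setminus E$ does so on all of $W$.

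\begin{proposition}
A compact set $E\subset\R^N$ is removable for Lipschitz solutions of the Lam\'e system if and only if $\kp(E)=0$.
\end{proposition}

\noindent\textbf{Proof. }If $u$ is Lipschitz, then $F=(a+b)\dv u+a\curl u$ is a bounded $\Lambda$-valued function, and $DF=\mathcal Lu$. Thus $E$ is removable when $\kp(E)=0$, by \S\ref{rem}.

Conversely, let $\mu$ be a non-zero measure on $E$ with $\|R\mu\|_\infty\le1$. Let $\mathcal E$ be the first column of Kelvin's fundamental solution of $\mathcal L$. The kernel $k'=\nabla\mathcal E$ is odd, smooth away from $0$ and homogeneous of degree $-n$. As in Lemma \ref{weak}, the operators associated with $k$ are bounded on $L^2(\mu)$. By \cite{DT}, this implies the $L^2(\mu)$ boundedness of the operators associated with any such kernel. Hence Theorem \ref{NTV}(b) applies to $k'$.

We define $\kp'$ and $P'$ in the same way as $\kp$ and $P$, using $k'$ in place of $k$. If $\kp'(E)=0$, then the proof of Lemma \ref{dual}(i) gives test functions $\sigma$ of arbitrarily small $L^1$ norm such that $P'\sigma>1$ on $E$. The weak type estimate then forces $\mu(E)=0$, which is false. Hence there is a non-zero measure $\mu'$ on $E$ for which $k'*\mu'$ is bounded. The field $u=\mathcal E*\mu'$ is Lipschitz and satisfies $\mathcal Lu=\mu'e_1$, so $E$ is not removable. \qed

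\end{document}
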